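\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mypart}[1]{\section*{#1}}
\newtheorem{mainthm}{Theorem}[section]
\renewcommand{\themainthm}{\thesection.\Alph{mainthm}}
\newtheorem{finalthm}{Theorem}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{fact}[subsubsection]{Fact}
\newtheorem{obsv}[subsubsection]{Observation}

\newcommand{\kk}{\Bbbk}
\newcommand{\D}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}

\title{The Betti Numbers of the Iterated Loop Spaces\\ of a Finite Complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a simply connected finite complex whose loop space homology, over a field of any characteristic, has exponential growth rate $\gamma>1$. We prove that, for every $r\geq 1$, the $n$-th Betti number of a component of $\Omega^rX$ is
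$(\kappa_r(n)+o(1))\,n^{m\gamma^{r-1}-1}\gamma^n$.
Here $m$ is a positive integer independent of $r$, and $\kappa_r$ is a nonzero periodic function. No formality, suspension or rationality hypothesis is made, and no prime is excluded. For $r$-connected $X$, the formula gives the size of the cohomology of the $r$-fold bar complex of the cochain algebra of $X$.
\end{abstract}

\mypart{Introduction}

The subject of this paper is the size of the homology of the iterated loop spaces $\Omega^rX$, where $X$ is a simply connected finite complex and the coefficients lie in a field $\kk$.

Fresse~\cite{Fresse} showed that the bar construction can be iterated on $E_\infty$-algebras. He also showed that the $r$-fold bar complex of the cochain algebra of $X$ computes the cohomology of $\Omega^rX$ when $X$ is $r$-connected. Each Betti number is then the outcome of a finite calculation, but the model does not say how these numbers behave in large degrees. A closed formula can hardly be expected, since the Poincar\'e series of $\Omega X$ may already be irrational~\cite{AnickSerre}. We give an asymptotic formula.

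Assume that $X$ is not $\kk$-acyclic, and put $\gamma=\limsup_n(\dim H_n(\Omega X))^{1/n}$. Let $\Omega^r_0X$ denote the component of the base point. Our main results, Theorem~\ref{thm:single} and Theorem~\ref{thm:main}, provide an integer $m\geq1$ with the following properties.
\begin{enumerate}
\item There is a constant $c>0$ such that
\[
\sum_{n\leq N}\gamma^{-n}\dim H_n(\Omega X)=\frac{c}{m!}N^m+O(N^{m-1}).
\]
\item If $\gamma>1$, then for every $r\geq1$ there is a periodic function $\kappa_r\geq0$, not identically zero, such that
\[
\dim H_n(\Omega^r_0X)=(\kappa_r(n)+o(1))\;n^{m\gamma^{r-1}-1}\,\gamma^n .
\]
\end{enumerate}
Thus the two numbers $\gamma$ and $m$ govern all the iterated loop spaces of $X$. Each further looping keeps the exponential rate and multiplies the exponent $m\gamma^{r-1}$ by $\gamma$. For instance, over any field, the cumulative Betti numbers of $\Omega^2_0(S^2\vee S^3)$ have order $n^{\gamma-1}\gamma^n$, where $\gamma$ is the golden ratio.

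\medskip
The first statement comes from the tensor product of local systems on $X$. This is the structure which makes the cohomology of the bar complex a Hopf algebra. Tensoring two truncations of the path fibration yields an estimate which compares the Betti numbers in an interval of degrees with those in a reflected interval. The estimate forces the asymptotic behaviour.

To iterate, we count Hopf algebra generators. Looping lowers the degree of each generator by one. In positive characteristic it also creates and destroys generators, but only in exponentially smaller numbers. The problem becomes one about the coefficients of $\exp(\lambda z^{-s}a(z))$, given those of $\exp(a(z))$. These series are not known to continue beyond their disc of convergence, so singularity analysis is unavailable. We use instead a central limit theorem for the number of factors of a monomial, together with a smoothing argument. The smoothing rests on the noncommutativity of $H_*(\Omega X)$.

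\medskip
Earlier results on the question are of three kinds.
\begin{enumerate}
\item\label{it:explicit} The homology of $\Omega^r\Sigma^rY$ is known explicitly~\cite{CLM}. Over $\mathbb{Q}$, Babenko~\cite{Babenko} and Lambrechts~\cite{Lambrechts} obtain precise growth results for classes of spaces whose Poincar\'e series have controlled singularities.
\item\label{it:rational} For a general rationally hyperbolic finite complex, F\'elix, Halperin and Thomas determine the ranks of the homotopy groups up to a subexponential factor~\cite{FHT09}. Liu, Liu and Liu~\cite{LLL} bound blocks of rational Betti numbers of $\Omega X$ between $c\gamma^n$ and $Cn^A\gamma^n$, for some $A$. Lyle~\cite{Lyle} proves the analogous lower bound for modules over local rings.
\item\label{it:modp} In positive characteristic, Henn~\cite{Henn} and Iriye~\cite{Iriye} compare the exponential rates of loop space homology and of homotopy groups. F\'elix, Halperin and Thomas~\cite{FHT93} show that $H_*(\Omega X)$ grows either polynomially or at least like $K^{\sqrt n}$. They conjecture exponential growth in the second case. Duan and Xie~\cite{DX} give a partial result in this direction.
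\end{enumerate}
The results in~(\ref{it:explicit}) concern special spaces. Those in~(\ref{it:rational}) and~(\ref{it:modp}) do not identify the factor in front of $\gamma^n$, even for $r=1$. Our formula identifies it for all $r$ and all fields. The conjecture of~\cite{FHT93} follows along the way.

Several of our tools have antecedents. Length functions and their averages along syzygies are used by Lyle~\cite[\S3]{Lyle}, and Lemma~\ref{lem:average} is a topological form of his device. Lemma~\ref{lem:central} adapts to Hopf algebras a theorem of~\cite{FHT02} on Lie algebras. Generators are counted through the Eilenberg--Moore spectral sequence in~\cite[\S6]{DX}. The analytic part draws on the Erd\H{o}s--Kac theorem and on the Mineka coupling, as they are used for random combinatorial structures (see~\cite{BN}).

\mypart{Contents}

The first part, \emph{``Background''}, collects what we need about local systems, Hopf algebras and power series.

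The second part, \emph{``Loop space homology and its generators''}, contains the proofs. In~\S\ref{sec:single} we treat the single loop space. In~\S\ref{sec:gen} we express the Poincar\'e series of $\Omega^r_0X$ through the generators of $H^*(\Omega X)$. In~\S\ref{sec:analysis}, which involves no topology, we extract coefficients from series of that form.

The last part, \emph{``The Betti numbers of iterated loop spaces''}, assembles these results and returns to the iterated bar complex.

\mypart{Background}

\subsection{Local systems of chain complexes}\label{bg:local}

Let $X$ be a pointed simply connected space. A local system is a functor from the $\infty$-groupoid of $X$ to the derived $\infty$-category of $\kk$. Equivalently, it is a dg-module over $C_*(\Omega X)$. We write $H_*(Q)$ for the homology of the fibre of $Q$, and $H_*(X;Q)$ for the homology of $X$ with coefficients in $Q$.

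Let $\D$ be the homotopy category of local systems whose fibre homology is bounded below and of finite type. It is triangulated, with $H_n(Q[1])=H_{n-1}(Q)$. Tensor products and Postnikov truncations are formed fibrewise.

Since $X$ is simply connected, an object with homology in the single degree $n$ is a sum of copies of the constant system $\kk[n]$. The Postnikov filtration therefore gives
\begin{equation}\label{eq:serre}
\dim H_n(X;Q)\leq\sum_i\dim H_i(X)\cdot\dim H_{n-i}(Q).
\end{equation}

Let $\iota$ be the inclusion of the base point. Put $R=\iota_!\kk$, the system of chains on the fibres of the path fibration. Then $H_*(R)=H_*(\Omega X)$ and $H_*(X;R)=\kk$. The projection formula $R\otimes Q\simeq\iota_!\iota^*Q$ gives
\begin{equation}\label{eq:free}
R\otimes Q\simeq\bigoplus_j R[j]^{\oplus\dim H_j(Q)}.
\end{equation}
We write $R_{\geq a}\to R\to R_{<a}$ for the truncation triangles of $R$.

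\subsection{Hopf algebras}\label{bg:hopf}

All Hopf algebras are graded, connected and of finite type. Commutativity is meant in the graded sense. We use three standard results from~\cite{MM}. A Hopf algebra is free over each Hopf subalgebra. Over a perfect field, a commutative Hopf algebra is, as an algebra, a tensor product of monogenic algebras (Borel's theorem). A Lie algebra $\g$ of primitive elements, restricted if the characteristic is positive, generates a copy of its enveloping algebra $u(\g)$, also restricted in that case. The primitives of $u(\g)$ are exactly $\g$.

We also need the depth theorem.

\begin{fact}[{\cite[Theorem A]{FHLT}}]\label{fact:depth}
Let $X$ be a simply connected finite complex and let $G=H_*(\Omega X;\kk)$. Then $\Ext^i_G(\kk,G)\neq0$ for some $i$. Equivalently, $\Tor^G_i(\kk,G^\vee)\neq0$, where $G^\vee$ is the graded dual of $G$.
\end{fact}

\subsection{Power series}\label{bg:series}

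For a series $f=\sum f_nz^n$ and an interval $I$, we put $f[I]=\sum_{n\in I}f_n$. We abbreviate $f[[x,y)]$ to $f[x,y)$, and likewise for closed intervals. Coefficients of negative index are zero. The symbol $|f|_1$ denotes $\sum|f_n|$.

\begin{fact}[{see \cite[\S\S XIII.1, XIII.5]{Feller}}]\label{fact:laplace}
Suppose that the Laplace transforms of a sequence of positive measures on $[0,\infty)$ converge on $(0,\infty)$ to the transform of a measure without atoms. Then the distribution functions converge at every positive point. In particular, if $f_n\geq0$ and $f(z)\sim m/(1-z)$ as $z\uparrow1$, then $f[0,N]\sim mN$.
\end{fact}

The next observation holds because the coefficients of $E$ decay exponentially.

\begin{obsv}\label{obs:factor}
Let $E$ be holomorphic on a disc of radius greater than $1$ about the origin.
\begin{enumerate}
\item If $f[0,N]=cN^m/m!+O(N^{m-1})$ with $m\geq1$, then $Ef$ satisfies the same estimate with the constant $cE(1)$.
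\item Suppose $f_n=(\kappa(n)+o(1))n^{\beta-1}$, where $\beta\geq1$ and $\kappa$ is $q$-periodic. Then $Ef$ satisfies the same estimate with the $q$-periodic function $\sum_iE_i\kappa(n-i)$. Its mean is $E(1)$ times the mean of $\kappa$.
\end{enumerate}
\end{obsv}

\mypart{Loop space homology and its generators}

\subsection*{Conventions}
From now on, $X$ is a simply connected finite complex which is not $\kk$-acyclic. We let $d\geq2$ be the top degree of $H_*(X)$. The Poincar\'e series of a space $Y$ is denoted by $P_Y$. We put
\[
b_n=\dim H_n(\Omega X),\qquad P=P_{\Omega X},
\]
and we let $\rho=1/\gamma$ be the radius of convergence of $P$. These data depend on $\kk$ only through its characteristic.

The bar complex bounds $b_n$ by an exponential, so $\rho>0$. If $P$ were a polynomial, the top corner of the Serre spectral sequence of the path fibration would survive. Hence $\rho\leq1$. The letter $C$ denotes constants which may change from line to line.

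\section{The single loop space}\label{sec:single}

\subsection*{Introduction}
The goal of this section is the following theorem, in which $\rho=1$ is allowed.

\begin{mainthm}\label{thm:single}
There are an integer $m$, with $1\leq m\leq d/2$, and a constant $c>0$ such that
\[
\sum_{n\leq N}\rho^nb_n=\frac{c}{m!}N^m+O(N^{m-1}).
\]
\end{mainthm}

In~\S\ref{ss:length} we introduce length functions and prove the reflection estimate. In~\S\ref{ss:average} we construct a length function whose Hilbert series is an explicit rational function comparable to $P$. In~\S\ref{ss:remainder} we apply the estimate to that length function.

\subsection{Length functions and the reflection estimate}\label{ss:length}

\subsubsection{Length functions}
A \emph{length function of width $e\geq0$} is a map $\theta$ from the isomorphism classes of $\D$ to $[0,\infty)$ with three properties:
\begin{enumerate}
\item[(L1)] $\theta(Q\oplus Q')=\theta(Q)+\theta(Q')$;
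\item[(L2)] $\theta(Q)\leq\theta(Q')+\theta(Q'')$ for every exact triangle $Q'\to Q\to Q''$;
\item[(L3)] $\theta(Q)\leq C\sum_{n=0}^e\dim H_n(Q)$, with $C$ independent of $Q$.
\end{enumerate}
Its \emph{Hilbert function} is $u(n)=\theta(R[-n])$, and its \emph{Hilbert series} is $U(t)=\sum_nu(n)t^n$. By (L3), we have $u(n)=0$ for $n<-e$, and $U(t)=O(P(t))$ as $t\uparrow\rho$.

The basic example is $\theta_0(Q)=\dim H_d(X;Q)$. It has width $d$ by~\eqref{eq:serre}, and its Hilbert series is $t^{-d}$.

\begin{obsv}\label{obs:length}
Let $\theta$ be a length function.
\begin{enumerate}
\item If $Q'\to Q\to Q''$ is an exact triangle and $H_*(Q'')$ lies in negative degrees, then $\theta(Q')=\theta(Q)$.
\item For all $Q$ and $n$, we have $\theta((R\otimes Q)[-n])=\sum_j\dim H_j(Q)\,u(n-j)$.
\end{enumerate}
\end{obsv}

The first assertion holds because $\theta$ vanishes on $Q''$ and on $Q''[-1]$. The second follows from~\eqref{eq:free}, since $\theta$ vanishes on the sum of the terms with $j>n+e$.

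\begin{lemm}\label{lem:reflection}
Let $\theta$ have width $e$, and put $w_a=b_a+\dots+b_{a+e}$. There is a constant $C$ such that, for $n\geq0$ and $0\leq a\leq n+1$,
\[
\Bigl|\sum_{i<a}\bigl(b_{n-i}\,u(i)-b_i\,u(n-i)\bigr)\Bigr|\leq C\,w_a\,w_{n+1-a}.
\]
\end{lemm}

\begin{proof}
Put $a'=n+1-a$ and $T=R_{\geq a}\otimes R_{\geq a'}$. We evaluate $\theta$ on the shift by $[-n]$ of the triangle
\[
T\longrightarrow R\otimes R_{\geq a'}\longrightarrow R_{<a}\otimes R_{\geq a'}.
\]
By Observation~\ref{obs:length}(2), the middle term gives $\sum_{j\geq a'}b_ju(n-j)=\sum_{i<a}b_{n-i}u(i)$.

The third term maps to $R_{<a}\otimes R$. The cone $R_{<a}\otimes R_{<a'}$ has homology in degrees at most $n-1$. By both parts of Observation~\ref{obs:length}, the third term gives $\sum_{i<a}b_iu(n-i)$.

By (L2), these two values differ by at most $\max\{\theta(T[-n]),\theta(T[1-n])\}$. By (L3), this is at most $C\dim H_{\leq n+e}(T)\leq Cw_aw_{a'}$.
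\end{proof}

A first consequence is the divergence of $P$ at $\rho$. This is known (see~\cite{AnickSing} and~\cite[Proposition 2.1]{LLL}).

\begin{lemm}\label{lem:diverge}
We have $P(t)\to\infty$ as $t\uparrow\rho$.
\end{lemm}

\begin{proof}
For $\theta_0$, Lemma~\ref{lem:reflection} reads $b_{n+d}\leq Cw_aw_{n+1-a}$. Suppose that $P(\rho)<\infty$. Then $M(N)=\sup_{n\geq N}\rho^nb_n$ tends to $0$, and the inequality gives $M(2N+d)\leq CM(N)^2$. Iterate this from some $N$ with $CM(N)\leq1/2$. We find that $M$ decays exponentially, which contradicts the definition of $\rho$.
\end{proof}

\subsection{A length function with rational Hilbert series}\label{ss:average}

The next lemma raises the order of the pole of a Hilbert series by one and lowers the width by two.

\begin{lemm}\label{lem:average}
Let $\theta$ have width $e$ and Hilbert series $U\neq0$. Suppose that $\liminf_{t\uparrow\rho}U(t)/P(t)=0$. Then $e\geq2$, and there is a length function of width $e-2$ with Hilbert series $t^2U(t)/(1-t/\rho)$.
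\end{lemm}

\begin{proof}
Choose a sequence $t\uparrow\rho$ along which $U(t)/P(t)\to0$. Let $\lim$ denote the limit along a nonprincipal ultrafilter on this sequence, and put
\[
\theta'(Q)=\lim\ \frac1{P(t)}\sum_{a\geq0}t^a\,\theta\bigl((Q\otimes R_{\geq a})[2-a]\bigr).
\]
By (L3), the coefficient of $t^a$ is at most $C(b_a+\dots+b_{a+l})$, where $C$ and $l$ depend on $Q$ but not on $a$. So $\theta'(Q)$ is finite. Properties (L1) and (L2) pass to $\theta'$. Moreover $\theta'(Q)=0$ if $H_*(Q)$ lies in degrees greater than $e-2$.

Let $n<0$. Then $R_{<a}[n+1-a]$ has homology in negative degrees. By (L2),
\[
\theta(R_{\geq a}[n+2-a])\leq\theta(R[n+2-a])=u(a-n-2).
\]
It follows that $\theta'(\kk[n])\leq\lim t^{n+2}U(t)/P(t)=0$. The Postnikov filtration of an arbitrary object $Q$ now gives
\[
\theta'(Q)\leq\sum_{n=0}^{e-2}\theta'(\kk[n])\dim H_n(Q).
\]
Thus $\theta'$ vanishes if $e<2$, and it is a length function of width $e-2$ otherwise.

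By Observation~\ref{obs:length}(2), we have
\[
\theta\bigl((R[-n]\otimes R_{\geq a})[2-a]\bigr)=\sum_{i\geq0}b_{a+i}\,u(n-2-i),
\]
a finite sum whose range does not depend on $a$. By Lemma~\ref{lem:diverge}, the quotient $\sum_at^ab_{a+i}/P(t)$ tends to $\rho^{-i}$. Hence $\theta'(R[-n])=\sum_{i\geq0}\rho^{-i}u(n-2-i)$. This gives the stated Hilbert series. In particular $\theta'\neq0$, so $e\geq2$.
\end{proof}

\begin{prop}\label{prop:top}
There is an integer $m$, with $1\leq m\leq d/2$, such that:
\begin{enumerate}
\item $(1-t/\rho)^mP(t)$ stays between two positive constants as $t\uparrow\rho$;
\item some length function of width $e=d-2m$ has Hilbert series $t^{-e}(1-t/\rho)^{-m}$.
\end{enumerate}
\end{prop}

\begin{proof}
Start from $\theta_0$ and apply Lemma~\ref{lem:average} for as long as its hypothesis holds. Let $m$ be the number of steps. Lemma~\ref{lem:diverge} gives $m\geq1$, and the decrease of the width gives $m\leq d/2$. The last length function satisfies $\liminf U/P>0$. Like every length function, it also satisfies $U=O(P)$.
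\end{proof}

\subsection{The main term and the remainder}\label{ss:remainder}

With $m$ and $e$ as in Proposition~\ref{prop:top}, we put
\[
g_n=\rho^nb_n,\qquad \hat g_a=g[a,a+e],\qquad \psi(n)=\binom{n+e+m-1}{m-1}.
\]
The first part of the proposition gives $g[0,N]=O(N^m)$. The length function of the second part has $u(n)=\rho^{-n-e}\psi(n)$ for $n\geq-e$. Subtract two instances of Lemma~\ref{lem:reflection} for this length function. For $0\leq a\leq a'\leq n+1$, we obtain
\begin{equation}\label{eq:reflect}
\Bigl|\sum_{a\leq i<a'}\bigl(g_{n-i}\psi(i)-g_i\psi(n-i)\bigr)\Bigr|
\leq C\bigl(\hat g_a\hat g_{n+1-a}+\hat g_{a'}\hat g_{n+1-a'}\bigr).
\end{equation}

\begin{lemm}\label{lem:pointwise}
We have $g_x=O(x^{m-1})$.
\end{lemm}

\begin{proof}
Let $x$ be large. Put $W(l)=x^{1-m}g[x-l,x+l]$ and $e'=e+1$. For $e'\leq l\leq x/2$, apply~\eqref{eq:reflect} with $a=x-l$ and $a'=x+l+1$, and average over $4x\leq n<5x$.

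In this range, $\psi(i)$ and $\psi(n-i)$ both have order $x^{m-1}$. The averages of $g_{n-i}$, $\hat g_{n+1-a}$ and $\hat g_{n+1-a'}$ are $O(x^{m-1})$, because $g[0,6x]=O(x^m)$. Therefore
\[
W(l-e')\leq W(l)\leq C\bigl(l+x^{1-m}(\hat g_a+\hat g_{a'})\bigr)\leq C\bigl(l+W(l+e')-W(l-e')\bigr).
\]
With $\vartheta=C/(1+C)<1$, this reads $W(l-e')\leq\vartheta\,(W(l+e')+l)$. Apply it for $l=e',3e',5e',\dots$, as long as $l\leq x/2$. The number $J$ of steps is at least a constant multiple of $x$. We get $W(0)\leq C+\vartheta^JW(x)$. Since $W(x)=O(x)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Put $h_n=g_n/\psi(n)$. Let $I$ and $I'$ be intervals of integers of equal length in $[N,4N)$. Then $I'=n-I$ for some $n$. By~\eqref{eq:reflect} and Lemma~\ref{lem:pointwise}, the sum of
\[
\psi(i)\psi(n-i)(h_{n-i}-h_i)
\]
over any subinterval of $I$ is $O(N^{2m-2})$. The function $1/(\psi(i)\psi(n-i))$ has supremum and total variation $O(N^{2-2m})$ on $I$. Summation by parts gives
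\begin{equation}\label{eq:equal}
h[I]-h[I']=O(1).
\end{equation}

Regard $[N,4N)$ as a circle. A rotation of $I$ is a union of at most two intervals. By~\eqref{eq:equal}, the sum of $h$ over it is $h[I]+O(1)$. Averaging over all rotations gives $h[I]=c_N|I|+O(1)$, where $c_N$ is the mean of $h$ on $[N,4N)$.

Taking $I=[2N,4N)$ shows that $c_{2N}-c_N=O(1/N)$. Hence $c_{2^j}=c+O(2^{-j})$ for some $c\geq0$. It follows that
\[
h[I]=c|I|+O(1)
\]
whenever $I$ lies in an interval of the form $[N,2N)$.

Suppose $m\geq2$. Summation by parts gives $\sum_{n\in I}(g_n-c\psi(n))=O(N^{m-1})$ for such intervals $I$. Summing over dyadic ranges gives the formula of the theorem.

Suppose $m=1$. Then $\psi=1$ and $g$ is bounded, so~\eqref{eq:reflect} gives~\eqref{eq:equal} for any two intervals of equal length in $[0,\infty)$. Thus $g[0,N)=g[N,2N)+O(1)=cN+O(1)$.

In both cases $c>0$, by the lower bound in Proposition~\ref{prop:top}(1).
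\end{proof}

\section{The generators and the effect of looping}\label{sec:gen}

\subsection*{Introduction}
In this section we assume $\rho<1$. Let $v_n$ be the dimension of the space of primitives of $H_n(\Omega X)$. It is also the number of algebra generators of $H^*(\Omega X)$ in degree $n$. We prove:

\begin{mainthm}\label{thm:gen}\hspace*{0pt}
\begin{enumerate}
\item There are constants $D$ and $K$ such that $v_n\leq K(1+\max_{1\leq j\leq D}v_{n+j})$ for all $n$.
\item For every $r\geq1$, we have
\[
P_{\Omega^r_0X}(t)=E_r(t)\exp\Bigl(\sum_{n\geq2r-1}v_nt^{\,n-r+1}\Bigr),
\]
where $E_r$ is holomorphic and has no zero on the disc $|t|<\sqrt\rho$, and $E_r(\rho)>0$.
\end{enumerate}
\end{mainthm}

The first assertion is proved in~\S\ref{ss:central} and the second in~\S\ref{ss:loop}.

\subsection{Primitives in neighbouring degrees}\label{ss:central}

Here we may take $\kk$ algebraically closed. Put $G=H_*(\Omega X)$. Let $\mathfrak z(D)_n$ be the space of primitives of degree $n$ which commute with all of $G_{\leq D}$.

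\begin{lemm}\label{lem:central}
For some $D\geq1$, the dimensions of the spaces $\mathfrak z(D)_n$ are bounded.
\end{lemm}

\begin{proof}
By Fact~\ref{fact:depth}, the bar complex computing $\Tor^G(\kk,G^\vee)$ contains a cycle which is not a boundary. This cycle involves finitely many elements of $G$. So there is a finitely generated subalgebra $G'$ for which the map
\begin{equation}\label{eq:tor}
\Tor^{G'}(\kk,G^\vee)\longrightarrow\Tor^G(\kk,G^\vee)
\end{equation}
is nonzero.

Suppose the lemma false. We construct homogeneous primitives $x_1,x_2,\dots$ which commute with $G'$, with each other and with themselves. We also require that $x_{j+1}$ does not lie in the subalgebra $Z_j$ generated by $x_1,\dots,x_j$.

Assume that $x_1,\dots,x_j$ are given. The primitives of $Z_j$ are spanned by the $x_i$ and, in characteristic $p$, by their iterated $p$-th powers. So they have dimension at most $j$ in each degree. Choose $D$ such that $G_{\leq D}$ contains the generators of $G'$ and the $x_i$. Choose $n$ with $\dim\mathfrak z(D)_n>2j$. There is a subspace $V\subset\mathfrak z(D)_n$ of dimension $j+1$ with $V\cap Z_j=0$.

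If $n$ is even or the characteristic is $2$, any nonzero element of $V$ will serve as $x_{j+1}$. Otherwise the squares of elements of $V$ lie in $\mathfrak z(D)_{2n}$. If one of these squares is outside $Z_j$, we take it as $x_{j+1}$. If none is, then squaring on $V$ is given by at most $j$ quadratic forms in $j+1$ variables. These have a common nontrivial zero, which we take as $x_{j+1}$.

The union $Z=\bigcup_jZ_j$ is a commutative Hopf subalgebra which is not finitely generated. By Borel's theorem, $Z=\bigotimes_{i\geq1}A_i$ with infinitely many monogenic factors $A_i\neq\kk$. Hence
\[
\Tor^Z(\kk,Z^\vee)=\operatorname{colim}_j\ \bigotimes_{i\leq j}\Tor^{A_i}(\kk,A_i^\vee).
\]
Each transition map tensors with the class of the augmentation in $\kk\otimes_{A_i}A_i^\vee$. This class is zero, because the generator of $A_i$ sends its dual element to the augmentation. So $\Tor^Z(\kk,Z^\vee)=0$.

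As $G$ is free over $Z$, the $Z$-module $G^\vee$ is a direct sum of shifts of $Z^\vee$. Therefore $\Tor^Z(\kk,G^\vee)=0$, and consequently $\Tor^{G'\otimes Z}(\kk,G^\vee)=0$. But the inclusion of $G'$ factors through the algebra map $G'\otimes Z\to G$. So the map~\eqref{eq:tor} is zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}(1)]
Since $G$ is cocommutative, its adjoint action preserves primitives. Let $y$ run over a homogeneous basis of $G_1\oplus\dots\oplus G_D$. Consider the map $x\mapsto(\ad(y)x)_y$ on the primitives of degree $n$. The identity $yx=\sum\pm(\ad(y')x)\,y''$, where $\sum y'\otimes y''$ is the coproduct of $y$, shows that its kernel lies in $\mathfrak z(D)_n$. Thus $v_n\leq C+\sum_{j=1}^Db_jv_{n+j}$.
\end{proof}

\subsection{The Poincar\'e series of the iterated loop spaces}\label{ss:loop}

Here we take $\kk$ to be a prime field. We write $f\equiv f'$ when the power series $f-f'$ converges for $|t|<\sqrt\rho$.

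\begin{obsv}\label{obs:log}
Let $H(t)$ be the Hilbert series of a tensor product of monogenic algebras, with $k_n$ factors generated in degree $n\geq1$. If $\sum k_nt^n$ converges for $|t|<\rho$, then $\log H\equiv\sum k_nt^n$.
\end{obsv}

Indeed, each factor contributes $t^n+O(|t|^{2n})$ to the logarithm, uniformly for $|t|\leq\sqrt\rho$.

In the next two lemmas, $Y$ is a connected loop space with finitely generated homotopy groups, and $P_Y$ converges for $|t|<\rho$. The first lemma also follows from~\cite{Browder}.

\begin{lemm}\label{lem:cover}
The universal cover $\tilde Y$ satisfies $\log P_{\tilde Y}\equiv\log P_Y$.
\end{lemm}

\begin{proof}
Connected covers of $Y$ are loop spaces. So it suffices to treat a connected cover $Y'\to Y$ whose group is $\mathbb Z$ or $\mathbb Z/\ell$, with $\ell$ prime. In the first case $Y\simeq S^1\times Y'$, and the claim is clear.

In the second case, form the circle bundle $S=Y'\times_{\mathbb Z/\ell}S^1$ over $Y$. The space $S$ is the mapping torus of a deck transformation. That transformation is a translation of a connected $H$-space, hence homotopic to the identity. So $P_S=(1+t)P_{Y'}$.

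The Euler class $\epsilon\in H^2(Y)$ comes from the Bockstein of a class of degree one, so it is primitive. Therefore $H^*(Y)$ is free over the subalgebra $\kk[\epsilon]/(\epsilon^h)$ which it generates, where $1\leq h\leq\infty$. With the convention $t^\infty=0$, the Gysin sequence gives
\[
P_S=P_Y\cdot\frac{(1-t^2)(1+t^{2h-1})}{1-t^{2h}}.
\]
Thus $P_{Y'}/P_Y$ has neither zeros nor poles in the open unit disc.
\end{proof}

\begin{lemm}\label{lem:loop}
If $Y$ is simply connected, then $\log P_{\Omega Y}\equiv t^{-1}\log P_Y$.
\end{lemm}

\begin{proof}
Let $k_n$ be the number of generators of $H^*(Y)$ in degree $n$. By Observation~\ref{obs:log}, we must show that $\log P_{\Omega Y}\equiv\sum k_{n+1}t^n$. In characteristic zero this holds because $Y$ is rationally a product of Eilenberg--Mac Lane spaces. So let $\kk=\mathbb F_p$.

We use the Eilenberg--Moore spectral sequence
\[
E^2=\Ext_{H^*(Y)}(\kk,\kk)\Rightarrow H_*(\Omega Y).
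\]
Since $Y$ is a loop space, this is a spectral sequence of Hopf algebras (see~\cite{Smith}). We call the Ext degree the \emph{weight}. The differential $d^l$ raises the weight by $l$ and lowers the total degree by one.

By Borel's theorem, $E^2$ is a tensor product with one factor for each generator $x$ of $H^*(Y)$. The factor is $\kk[y]$ if $x^2=0$. It is $\Lambda(y)$ if $x$ has infinite height. It is $\Lambda(y)\otimes\kk[y']$ if $x$ has height $p^h>2$. Here $y$ has weight $1$ and degree $|x|-1$, while $y'$ has weight $2$ and degree $p^h|x|-2$. Both are primitive.

We claim that $E^l=u(\g^l)$ for every $l\geq2$, where $\g^l$ is an abelian restricted Lie algebra with two properties:
\begin{enumerate}
\item[(i)] its elements of odd degree have weight $1$;
\item[(ii)] the $p$-th power map $F$ is injective in weights greater than $l$.
\end{enumerate}
For $l=2$ this is visible from the description above.

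Assume the claim for $l$. The differential $d^l$ preserves the primitives $\g^l$, and its values have weight at least $3$. By~(i), it vanishes in even degrees, and $W=d^l(\g^l)$ lies in weight $l+1$ and in even degrees. Write $\g^l=\mathfrak h\oplus V$, where $\mathfrak h$ is the kernel of $d^l$. This kernel is a restricted subalgebra.

The algebra $E^l$ is free over $u(\mathfrak h)$ on the squarefree monomials in a basis of $V$. As a complex, it is the Koszul complex of $u(\mathfrak h)$ on a basis of $W$. By~(ii), $W$ generates a polynomial Hopf subalgebra of $u(\mathfrak h)$, and $u(\mathfrak h)$ is free over it. Hence
\[
E^{l+1}=u(\g^{l+1}),\qquad\text{where}\quad \g^{l+1}=\mathfrak h\Big/\bigoplus_{i\geq0}F^iW .
\]
Property~(i) persists. To check~(ii), let $\xi\in\mathfrak h$ have weight greater than $l+1$, and suppose $F\xi=F^iw$ with $0\neq w\in W$. Comparing weights gives $i\geq1$. Then $\xi=F^{i-1}w$, by~(ii) for $\g^l$. This proves the claim.

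Thus $E^\infty=u(\g^\infty)$, where $\g^\infty$ is a subquotient of $\g^2$. In degree $n$, the part of $\g^2$ of weight $1$ has dimension $k_{n+1}$. Let $\varepsilon_n$ be the dimension of the part of weight at least $2$. A generator $x$ contributes at most $1$ to $\varepsilon_n$, and it contributes only if $|x|\leq n/2+1$. So $\sum\varepsilon_nt^n$ converges for $|t|<\sqrt\rho$.

Each class lost in weight $1$ is matched with a class lost in higher weight, one degree lower. Therefore
\[
|\dim\g^\infty_n-k_{n+1}|\leq\varepsilon_n+\varepsilon_{n-1}.
\]
The Poincar\'e--Birkhoff--Witt theorem and Observation~\ref{obs:log} now give the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}(2)]
Observation~\ref{obs:log} gives $\log P\equiv\sum v_nt^n$. If $Y=\Omega^r_0X$, then $\Omega^{r+1}_0X\simeq\Omega\tilde Y$. By induction on $r$, the two lemmas give
\[
\log P_{\Omega^r_0X}\equiv\sum_{n\geq r}v_nt^{\,n-r+1}.
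\]
At each stage this relation shows that $P_{\Omega^r_0X}$ converges for $|t|<\rho$, as the next stage requires. Dropping finitely many terms does not affect the relation. So $E_r$ is the exponential of a real power series which converges for $|t|<\sqrt\rho$.
\end{proof}

\section{The coefficients of a shifted exponential}\label{sec:analysis}

\subsection*{Introduction}
This section is independent of the previous two. Fix an integer $s\geq0$ and a real number $\lambda$. We assume that either $\lambda>1$, or $\lambda=1$ and $s=0$. Let $a(z)=\sum_{n>2s}a_nz^n$ have nonnegative coefficients, and put $g=\exp(a)$. We make two hypotheses:
\begin{enumerate}
\item[(H1)] $g[0,N]=cN^m/m!+O(N^{m-1})$, where $c>0$ and $m\geq1$ is an integer;
\item[(H2)] $a_n\leq K\max_{1\leq j\leq D}a_{n+j}+O(\eta^n)$, where $K\geq1$ and $0<\eta<1$.
\end{enumerate}
We put
\[
f=\exp(\lambda z^{-s}a),\qquad\beta=m\lambda,\qquad q=D!,\qquad\bar\kappa=c^\lambda/\Gamma(\beta).
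\]

\begin{mainthm}\label{thm:analysis}
Under these hypotheses, $f_n=(\kappa(n)+o(1))\,n^{\beta-1}$, where $\kappa$ is a $q$-periodic function of mean $\bar\kappa$.
\end{mainthm}

Most of the work goes into the estimate
\begin{equation}\label{eq:block}
f[n,n+q)\sim q\,\bar\kappa\,n^{\beta-1}.
\end{equation}
We prove it for $\lambda=1$ in~\S\ref{ss:one} and for $\lambda>1$ in~\S\ref{ss:shift}. In~\S\ref{ss:residue} we separate the residue classes.

\subsection{Smoothing, and the case $\lambda=1$}\label{ss:one}

\subsubsection{First consequences of the hypotheses}
By (H1), we have $g_n=O(n^{m-1})$. As $z\uparrow1$, we also have $g(z)\sim c(1-z)^{-m}$ and $g'(z)\sim cm(1-z)^{-m-1}$. So $za'(z)\sim m/(1-z)$, and we obtain
\begin{equation}\label{eq:mertens}
\sum_{n\leq N}na_n\sim mN,\qquad\sum_{n\leq N}a_n=m\log N+O(1).
\end{equation}
The first estimate is Fact~\ref{fact:laplace}. It shows that $\sum_{n\leq N}a_n$ differs by a bounded amount from $a(e^{-1/N})=\log g(e^{-1/N})$, which gives the second.

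Choose $j(n)\in\{1,\dots,D\}$ such that $a_{n+j(n)}$ is as large as possible. Put $\omega_n=\min\{a_n,a_{n+j(n)}\}/(D+1)$. Each index occurs in at most $D+1$ of the pairs $\{n,n+j(n)\}$. Together with (H2), this gives, for some $\delta>0$,
\begin{equation}\label{eq:pairs}
\sum_n\omega_nz^n(1+z^{j(n)})\leq a(z)\ \text{ coefficientwise},\qquad\omega_n\geq\delta a_n-O(\eta^n).
\end{equation}

Put $B_j=(1+z^j)/2$ for $1\leq j\leq D$. The nonzero coefficients of $B_j^k$ form a unimodal sequence with sum $1$ and maximum $O(k^{-1/2})$. Since $j$ divides $q$, it follows that
\begin{equation}\label{eq:binomial}
|(1-z^q)B_j^k|_1=O(k^{-1/2}).
\end{equation}

\begin{lemm}\label{lem:one}
The estimate~\eqref{eq:block} holds if $\lambda=1$ and $s=0$.
\end{lemm}

\begin{proof}
Here $f=g$. For a polynomial $\varphi$, put $\|\varphi\|=\limsup_nn^{1-m}|(\varphi g)_n|$. Then $\|\varphi\|\leq C|\varphi|_1$ and $\|B_j\varphi\|\leq\|\varphi\|$.

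By~\eqref{eq:pairs}, we can write $za'=\sum_i2i\omega_iz^iB_{j(i)}+\sum_i\tau_iz^i$ with $\tau_i\geq0$. The identity $z(\varphi g)'=za'\varphi g+z\varphi'g$ then gives
\[
n(\varphi g)_n=\sum_i2i\omega_i\,(B_{j(i)}\varphi g)_{n-i}+\sum_i\tau_i\,(\varphi g)_{n-i}+O(n^{m-1}).
\]
By~\eqref{eq:mertens}, we have $\sum_{i\leq N}(2i\omega_i+\tau_i)\sim mN$. Hence
\[
n^{-m}\sum_{i\leq n}(2i\omega_i+\tau_i)(n-i)^{m-1}\longrightarrow m\int_0^1(1-x)^{m-1}dx=1,
\]
and the terms with $n-i$ bounded are negligible. By~\eqref{eq:pairs}, the weights $2i\omega_i$ contribute at least a fixed amount $\delta'>0$ to this sum for large $n$. Dividing the identity by $n^m$, we obtain
\[
\|\varphi\|\leq(1-\delta')\|\varphi\|+\delta'\max_j\|B_j\varphi\|.
\]
That is, $\|\varphi\|\leq\max_j\|B_j\varphi\|$.

Apply this inequality $Dk$ times. Some index $j$ occurs at least $k$ times, so $\|\varphi\|\leq\max_j\|B_j^k\varphi\|$. By~\eqref{eq:binomial}, we get $\|1-z^q\|=0$. This means that $g_{n+q}-g_n=o(n^{m-1})$.

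For fixed $l$, it follows that $g[n,n+lq)=l\,g[n,n+q)+o(n^{m-1})$. By (H1), for large $n$ the left side differs from $lq\bar\kappa n^{m-1}$ by at most $Cn^{m-1}$, with $C$ independent of $l$. Dividing by $l$ and letting $l\to\infty$ gives~\eqref{eq:block}.
\end{proof}

\subsection{The case $\lambda>1$}\label{ss:shift}

The factor $z^{-s}$ moves a monomial with $N$ factors by $sN$. In degree $n$, the number $N$ fluctuates on the scale
\[
\sigma=\sqrt{\beta\log n}.
\]
We first evaluate sums of coefficients over intervals of length $\varepsilon\sigma$. Then we show that sums of $q$ consecutive coefficients are nearly constant on such intervals. We begin with the unshifted powers $g^w=\exp(wa)$.

\begin{lemm}\label{lem:power}
Let the integers $x,l$ and the real number $w$ vary so that $x\to\infty$, $l\to\infty$, $l=o(x)$ and $w\to\lambda$. Then $g^w[x,x+l)\sim\bar\kappa\,l\,x^{mw-1}$.
\end{lemm}

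\begin{proof}
Write $g^w=g\cdot g^{w-1}$. Eventually $w>1$, so the second factor has nonnegative coefficients. Consider the measure with mass $x^{-m(w-1)}(g^{w-1})_i$ at the point $i/x$. Its Laplace transform at $y>0$ is
\[
\bigl(x^{-m}g(e^{-y/x})\bigr)^{w-1}\longrightarrow(cy^{-m})^{\lambda-1}.
\]
By Fact~\ref{fact:laplace}, the measure converges to $c^{\lambda-1}v^{\beta-m-1}dv/\Gamma(\beta-m)$.

By (H1), we have, uniformly for $0\leq i\leq x$,
\[
g[x-i,x-i+l)=l\,x^{m-1}\Bigl(\frac{c\,(1-i/x)^{m-1}}{\Gamma(m)}+o(1)\Bigr).
\]
For $x<i<x+l$ the left side is $O(lx^{m-1})$, and the measure of this range tends to $0$. So $g^w[x,x+l)/(lx^{mw-1})$ tends to
\[
\frac{c^\lambda}{\Gamma(m)\Gamma(\beta-m)}\int_0^1(1-v)^{m-1}v^{\beta-m-1}dv=\bar\kappa.\qedhere
\]
\end{proof}

\begin{lemm}\label{lem:window}
Fix $\varepsilon>0$. If $l\sim\varepsilon\sigma$ as $n\to\infty$, then $f[n,n+l)\sim\bar\kappa\,l\,n^{\beta-1}$.
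\end{lemm}

\begin{proof}
Put $J=[n,n+l)$ and $A^{(N)}=\lambda^Na^N/N!$. Then
\begin{equation}\label{eq:expand}
f[J]=\sum_NA^{(N)}[J+sN].
\end{equation}
The series $A^{(N)}$ has order at least $(2s+1)N$. For large $n$, the nonzero terms therefore have $J+sN\subset[n,3n]$.

Put $y_N=(N-\sigma^2)/\sigma$. Fix a real number $\xi$ and put $w=\lambda e^{\xi/\sigma}$. Then
\[
n^{mw}=n^\beta\exp\bigl(\sigma^2(e^{\xi/\sigma}-1)\bigr)=n^\beta e^{\xi\sigma+\xi^2/2+o(1)}.
\]
Let $I$ be an interval whose length has order $\sigma$ and whose left endpoint $x$ lies in $[n/2,4n]$. Lemma~\ref{lem:power} gives, uniformly in $x$,
\begin{equation}\label{eq:mgf}
\sum_Ne^{\xi y_N}A^{(N)}[I]=e^{-\xi\sigma}g^w[I]\sim\bar\kappa\,|I|\,x^{\beta-1}e^{\xi^2/2}.
\end{equation}
Give the point $y_N$ the probability $A^{(N)}[I]/g^\lambda[I]$. By~\eqref{eq:mgf}, the moment generating function of this law tends to $e^{\xi^2/2}$. So the law tends to the standard normal law $\Phi$.

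Now fix $0<\tau<\varepsilon/(s+1)$. Split the sum~\eqref{eq:expand} into the blocks $i\tau\leq y_N<(i+1)\tau$, for $i\in\mathbb Z$. Within one block, the intervals $J+sN$ contain a common interval $I_i^-$ and lie in a common interval $I_i^+$, with $|I_i^\pm|\sim(\varepsilon\pm s\tau)\sigma$.

Let $T_i$ be the contribution of the $i$-th block, divided by $\bar\kappa\sigma n^{\beta-1}$. For fixed $i$, the intervals $I_i^\pm$ start at $n+O(\log n)$. So the lower and upper limits of $T_i$ lie between the two numbers
\[
(\varepsilon\pm s\tau)\,\Phi\bigl([i\tau,(i+1)\tau)\bigr).
\]
Moreover $T_i\leq Ce^{-|i|\tau}$ for all $i$ and all large $n$. This follows from~\eqref{eq:mgf} with $\xi=\pm1$, applied to $I_i^+$ for each block with a nonzero term. By dominated convergence, the lower and upper limits of $\sum_iT_i$ lie in $[\varepsilon-s\tau,\varepsilon+s\tau]$. Letting $\tau\to0$ proves the lemma.
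\end{proof}

\begin{lemm}\label{lem:smooth}
We have $\max_{x\leq2n}|f_x-f_{x-q}|=O(n^{\beta-1}/\sigma)$.
\end{lemm}

\begin{proof}
Fix $1<\lambda'<\lambda$. Put $\beta'=m\lambda'$ and $f^\flat=\exp(\lambda'z^{-s}a)$. Lemma~\ref{lem:window} applies to $f^\flat$. Covering by consecutive intervals of the form $[x,x+\lceil\sqrt{\log x}\rceil)$, we deduce that
\begin{equation}\label{eq:flat}
f^\flat[I]=O(\sigma n^{\beta'-1})
\end{equation}
for every interval $I\subset(-\infty,2n]$ of length $O(\sigma)$.

By~\eqref{eq:mertens} and~\eqref{eq:pairs}, there is an index $j\leq D$, depending on $n$, such that the polynomial
\[
\alpha(z)=(\lambda-\lambda')\sum_{i\leq n,\ j(i)=j}\omega_iz^{i-s}
\]
has $\mu=\alpha(1)\geq\delta'\sigma^2$, with $\delta'>0$ fixed. By~\eqref{eq:pairs}, we can write
\[
(\lambda-\lambda')z^{-s}a=2\alpha B_j+\chi\pmod{z^{2n+1}},
\]
where $\chi$ is a polynomial of degree at most $2n$ with nonnegative coefficients. By~\eqref{eq:mertens}, we have $2\mu+\chi(1)=(\beta-\beta')\log n+O(1)$. Exponentiating gives
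\[
(1-z^q)f=e^\chi\sum_{k\geq0}\frac{(2\alpha)^k}{k!}\,(1-z^q)B_j^kf^\flat\pmod{z^{2n+1}}.
\]
Let $M_k$ be the largest absolute value of a coefficient of $(1-z^q)B_j^kf^\flat$ in degrees at most $2n$. Then
\begin{equation}\label{eq:poisson}
\max_{x\leq2n}|f_x-f_{x-q}|\leq C\,n^{\beta-\beta'}\sum_ke^{-2\mu}\frac{(2\mu)^k}{k!}M_k .
\end{equation}
It remains to show that the sum on the right is $O(n^{\beta'-1}/\sigma)$.

By~\eqref{eq:flat}, we have $M_k=O(\sigma n^{\beta'-1})$ for all $k$. By Chebyshev's inequality, the Poisson weights with $k<\mu$ have total at most $2/\mu=O(\sigma^{-2})$. These terms therefore satisfy the required bound.

For $k\geq\mu$, write $k=k_1+k_2$ with $k_1,k_2\geq\mu/3$. Cut the sequence of binomial coefficients of $B_j^{k_2}$ into blocks of $\lceil\sigma\rceil$ consecutive terms. By unimodality, the maximum on a block is at most the mean on the next block towards the mode, with at most three exceptional blocks. So the sum of the block maxima is $O(1/\sigma)$. Together with~\eqref{eq:flat}, this shows that the coefficients of $B_j^{k_2}f^\flat$ in degrees at most $2n$ are $O(n^{\beta'-1})$. Multiplying by $(1-z^q)B_j^{k_1}$ and using~\eqref{eq:binomial}, we get $M_k=O(n^{\beta'-1}/\sigma)$. The lemma now follows from~\eqref{eq:poisson}.
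\end{proof}

\begin{lemm}\label{lem:block}
The estimate~\eqref{eq:block} holds if $\lambda>1$.
\end{lemm}

\begin{proof}
Put $S(x)=f[x,x+q)$. By Lemma~\ref{lem:window}, the mean of $S$ over $n\leq x<n+\varepsilon\sigma$ is $(q\bar\kappa+o(1))n^{\beta-1}$. We have $S(x+1)-S(x)=f_{x+q}-f_x$. By Lemma~\ref{lem:smooth}, $S$ varies by at most $C\varepsilon n^{\beta-1}$ on that range, with $C$ independent of $\varepsilon$. Let $\varepsilon\to0$.
\end{proof}

\subsection{The residue classes}\label{ss:residue}

\begin{proof}[Proof of Theorem~\ref{thm:analysis}]
For a $q$-th root of unity $\zeta$, put
\[
S_\zeta(n)=n^{1-\beta}\sum_{n\leq x<n+q}\zeta^xf_x .
\]
Then $n^{1-\beta}f_n=q^{-1}\sum_\zeta\zeta^{-n}S_\zeta(n)$, and $S_1(n)\to q\bar\kappa$ by~\eqref{eq:block}. So it suffices to show that every $S_\zeta$ converges. The estimate~\eqref{eq:block} gives $f_{n+q}-f_n=o(n^{\beta-1})$, and hence
\begin{equation}\label{eq:twist}
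\limsup_n|S_\zeta(n)|\leq q\bar\kappa,\qquad S_\zeta(n+1)-S_\zeta(n)\to0 .
\end{equation}
Write $\lambda z^{-s}a=\sum_i\alpha_iz^i$. We distinguish two cases.

Suppose that the sum of the $\alpha_i$ with $\zeta^i\neq1$ is finite. Then $f(\zeta z)=f(z)\chi(z)$, where $\chi=\exp\sum\alpha_i(\zeta^i-1)z^i$ has absolutely summable coefficients. By~\eqref{eq:block} and dominated convergence, $S_\zeta(n)\to q\bar\kappa\chi(1)$.

Suppose that this sum is infinite. Put $\pi_k=\sum_{i\leq k}\alpha_iz^i$, and write $f=e^{\pi_k}f^{(k)}$. The series $f^{(k)}$ arises from deleting finitely many terms of $a$. This deletion preserves (H2). By Observation~\ref{obs:factor}, it preserves (H1) and multiplies $\bar\kappa$ by $e^{-\pi_k(1)}$. So~\eqref{eq:twist} holds, with that constant, for the sums $S^{(k)}_\zeta$ attached to $f^{(k)}$. By dominated convergence, $S_\zeta(n)=e^{\pi_k(\zeta)}S_\zeta^{(k)}(n)+o(1)$. Therefore
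\[
\limsup_n|S_\zeta(n)|\leq q\bar\kappa\exp\Bigl(-\sum_{i\leq k}\alpha_i(1-\operatorname{Re}\zeta^i)\Bigr).
\]
The right side tends to $0$ as $k\to\infty$. So $S_\zeta(n)\to0$.
\end{proof}

\mypart{The Betti numbers of iterated loop spaces}

We now combine the three sections. Recall that $X$ is a simply connected finite complex, that $\kk$ is any field, and that $1/\gamma$ is the radius of convergence of the Poincar\'e series of $\Omega X$. Let $m$ be the integer of Theorem~\ref{thm:single}.

\begin{finalthm}\label{thm:main}
Suppose that $\gamma>1$. There is an integer $q\geq1$ with the following property. For every $r\geq1$, there is a $q$-periodic function $\kappa_r\geq0$, not identically zero, such that
\[
\dim H_n(\Omega^r_0X;\kk)=(\kappa_r(n)+o(1))\;n^{m\gamma^{r-1}-1}\,\gamma^n\qquad(n\to\infty).
\]
In particular, $\sum_{i\leq n}\dim H_i(\Omega^r_0X;\kk)$ lies between two positive constant multiples of $n^{m\gamma^{r-1}-1}\gamma^n$, for all $n\geq1$.
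\end{finalthm}

\begin{proof}
Put $s=r-1$, $\lambda=\gamma^s$ and $a(z)=\sum_{n>2s}\rho^nv_nz^n$.

By Theorem~\ref{thm:gen}(2) for the single loop space, $\exp(a(z))$ is the product of $P(\rho z)$ with a function which is holomorphic for $|z|<\rho^{-1/2}$ and positive at $z=1$. So (H1) follows from Theorem~\ref{thm:single} and Observation~\ref{obs:factor}(1). Hypothesis (H2) follows from Theorem~\ref{thm:gen}(1), with $\eta=\rho$ and with $D$ independent of $r$.

By Theorem~\ref{thm:gen}(2), we have
\[
P_{\Omega^r_0X}(\rho z)=E_r(\rho z)\exp(\lambda z^{-s}a(z)).
\]
Theorem~\ref{thm:analysis} and Observation~\ref{obs:factor}(2) give the formula, with $q=D!$. The mean of $\kappa_r$ is $E_r(\rho)\bar\kappa$, which is positive.
\end{proof}

The periodic factor cannot be dropped, since $\Omega(S^3\vee S^3)$ has no homology in odd degrees. The bound $m\leq d/2$ is attained by the product of $m$ copies of $S^2\vee S^2$. For that space $P=(1-2t)^{-m}$, and the power of $n$ in Theorem~\ref{thm:main} is $m2^{r-1}-1$.

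\medskip
Suppose that $\kk$ is a prime field and that $X$ is $r$-connected. Let $\bar N^*(X)$ be the $E_\infty$-algebra of reduced normalized cochains on a simplicial model of $X$. By the concluding part of~\cite{Fresse}, the $r$-fold bar complex $B^r\bar N^*(X)$ computes the reduced cohomology of $\Omega^rX$. So Theorem~\ref{thm:main} gives:

\begin{finalthm}
Under these assumptions, and if $\gamma>1$, we have
\[
\dim H^n(B^r\bar N^*(X))=(\kappa_r(n)+o(1))\;n^{m\gamma^{r-1}-1}\,\gamma^n .
\]
\end{finalthm}

The integer $m$ can also be read from the generators. The next statement combines Theorem~\ref{thm:single} with the estimate~\eqref{eq:mertens} for $r=1$.

\begin{finalthm}
Let $X$ be a simply connected finite complex which is not $\kk$-acyclic. If $\gamma=1$, then
\[
\sum_{n\leq N}\dim H_n(\Omega X;\kk)=\frac{c}{m!}N^m+O(N^{m-1}).
\]
If $\gamma>1$, then the dimensions $v_n$ of the spaces of primitives of $H_*(\Omega X;\kk)$ satisfy
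\[
\sum_{n\leq N}n\,\gamma^{-n}v_n\sim mN .
\]
\end{finalthm}

In particular, the primitives grow exponentially unless the loop space homology grows polynomially, as conjectured in~\cite{FHT93}. For $\kk=\mathbb Q$, the number $v_n$ is the rank of $\pi_{n+1}(X)$.

Our arguments leave two questions unanswered. Theorem~\ref{thm:single} shows that $(1-t/\rho)^mP(t)$ tends to $c$ as $t\uparrow\rho$, but we do not prove that $P$ continues meromorphically past $\rho$. We also obtain the asymptotic behaviour of the $v_n$ only on average.

\end{document}
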